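\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal localization in rough media]{Schatten classes and optimal localization for elliptic problems in rough media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Galerkin approximation of the equation $-\dv A(x)\nabla u=f$ in a bounded domain of $\R^d$, $d\geq 2$, where the uniformly positive matrix $A(x)$ is merely bounded and measurable. Each cell of a mesh of size $h$ carries $m$ trial functions, built from the values of $A$ in $\ell$ surrounding layers of cells. We prove that the energy error $O(h)$ is attainable uniformly in $A$ if and only if $m\ell^d$ is at least of order $|\log h|^{d-1}$. Behind this result is the sharp bound $\exp(-cn^{1/(d-1)})$ for the Kolmogorov widths of local solutions. This bound also yields the super-exponential decay conjectured by Hauck and Peterseim, and it extends to the Maxwell and Helmholtz equations.
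\end{abstract}

\maketitle

\section{Introduction}

If the matrix $A(x)$ in the Dirichlet problem
\begin{equation}
-\dv A(x)\nabla u=f,\qquad u\in H^1_0(\Omega),\quad f\in L_2(\Omega),\quad \Omega\subset\R^d,
\label{eq:main}
\end{equation}
is only measurable, bounded and uniformly positive, then trial functions have to be adapted to the medium. On a mesh of size $h$ one wants the energy error $O(h)$, with $m$ functions per cell, each of them supported in, and computed from, $\ell$ layers of neighbouring cells. Two constructions achieve this. In the localized orthogonal decomposition of M\aa lqvist and Peterseim \cite{MP} (see also \cite{O}), $m$ is fixed and $\ell$ is of order $|\log h|$. In the spectral method of Babu\v{s}ka and Lipton \cite{BL}, $\ell$ is fixed, and the best estimate known to us, due to Ma \cite{Ma}, requires $m$ of order $|\log h|^d$. In both cases $m\ell^d$ is of order $|\log h|^d$. The localization problem asks how small $m$ and $\ell$ can really be.

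This problem is solved in \S 4. We show that the least possible worst-case error $\cE$ of a method with parameters $h$, $\ell$, $m$ satisfies
\begin{equation}
c\,(hm^{-1/d}+e^{-C\nu})\leq \cE\leq C\,(hm^{-1/d}+e^{-c\nu}),\qquad \nu=(m\ell^d)^{1/(d-1)}.
\label{eq:law}
\end{equation}
Thus the exact threshold is $m\ell^d\asymp|\log h|^{d-1}$. With one function per cell, patches of width $h|\log h|^{(d-1)/d}$ are sufficient and narrower ones are not. The lower bound comes from the locality of the information about $A$, rather than from the size of the supports. If the whole of $A$ may be used, then $O(\log|\log h|)$ functions per cell, with supports of width $O(h)$, are enough.

The upper bound in (\ref{eq:law}) rests on a result of independent interest, proved in \S 3. Let $T$ restrict solutions of $\dv A\nabla u=0$ from a domain to a strictly smaller one. Its singular numbers, which are the Kolmogorov widths of the set of local solutions, obey the estimate
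\begin{equation}
s_n(T)\leq C\exp(-cn^{1/(d-1)}).
\label{eq:widths}
\end{equation}
This is the same rate as for harmonic functions. It holds for non-symmetric systems and up to an arbitrary Dirichlet boundary. The Maxwell and Helmholtz equations, which are not coercive, are treated in \S 6.

In \cite{BL} the bound (\ref{eq:widths}) was obtained with any exponent less than $1/(d+1)$ in place of $1/(d-1)$; see also \cite{MSD} and, in the context of inverse problems, \cite{KRS}. The exponent was raised to $1/d$ in \cite{Ma}. Correspondingly, the Green function was known to admit separable approximations of accuracy $\varepsilon$ with $O(|\log\varepsilon|^{d+1})$ terms (Bebendorf and Hackbusch \cite{BH}) and then with $O(|\log\varepsilon|^{d})$ terms \cite{Ma}. We obtain $O(|\log\varepsilon|^{d-1})$. Bases with supports of width $O(h)$ and $O(|\log h|^{d+1})$ functions per node were constructed by Grasedyck, Greff and Sauter \cite{GGS}. The width $h|\log h|^{(d-1)/d}$ was predicted by Hauck and Peterseim \cite{HP} (see also \cite{FHKP}). Their argument depends on a conjecture about the decay of a certain singular number and on a stability assumption. In \S 5 we prove the conjecture and show that the stability assumption can fail, so that (\ref{eq:law}) does need a different construction.

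Our method comes from scattering theory. To show that $\langle x\rangle^{-r}(H-z)^{-N}$ is of trace class for $H=M^{-1}(x)P(D)$ with non-smooth $M$, Yafaev \cite{Y} shares the weight among the $N$ resolvents. Each factor then lies in a Schatten class $\mathfrak S_p$ with a large $p$, and the H\"older inequality lowers the index to $p/N$ without any differentiation of $M$. We share in the same way the gap between the two domains among $N$ thin layers, but we do not stop at the trace class. We let $N\to\infty$, so that the index $q=p/N$ tends to zero. The sum $\sum s_n^q$ then controls the number of singular numbers exceeding $e^{-1/q}$, and (\ref{eq:widths}) follows from
\[
\sum_n s_n(T)^q\leq Cq^{1-d},\qquad 0<q\leq1.
\]

Iteration of the Caccioppoli inequality over thin layers goes back to \cite{BH,BL}. There a finite-dimensional space is removed in each layer, and the dimensions add up. The H\"older inequality replaces this sum by an average, which saves a factor $N$. A related saving occurs in the determinant arguments of Colding and Minicozzi \cite{CM}, Li \cite{Li} and Li and Wang \cite{LW}, who bound the dimension of the space of entire solutions of polynomial growth. For a scalar symmetric equation and concentric balls, (\ref{eq:widths}) can also be deduced from the estimate of Gram determinants in \cite{LW}, although we have not seen this conclusion drawn.

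\section{Preliminaries}

{\bf 1.}
Let $T$ be a bounded operator between Hilbert spaces. For $s>0$, denote by $n(s,T)$ the supremum of the dimensions of finite-dimensional subspaces on which $\|Tf\|>s\|f\|$ for all $f\neq0$. This inequality survives a small perturbation of the subspace, so the subspaces may be taken from any dense linear set. If $n(s,T)<\infty$ for all $s>0$, then $T$ is compact and $n(s,T)$ counts its singular numbers $s_1(T)\geq s_2(T)\geq\cdots$ exceeding $s$. By the Schmidt expansion, for every $n$ there is a subspace $W$ such that
\begin{equation}
\dim W\leq n,\qquad \dist(Tf,W)\leq s_{n+1}(T)\|f\|\quad\text{for all } f.
\label{eq:schmidt}
\end{equation}
The class $\mathfrak S_p$, $p>0$, is defined by the finiteness of
\begin{equation}
\Sigma_p(T)=\sum_{n\geq1}s_n(T)^p=p\int_0^\infty s^{p-1}n(s,T)\,ds.
\label{eq:sigma}
\end{equation}
We use the H\"older inequality in the following form. It is essential that it contains no constant, however small $p/N$ may be.

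\begin{proposition}\label{holder}
If $T=T_1T_2\cdots T_N$, where $T_j\in\mathfrak S_p$ for some $p>0$, then
\[
\Sigma_{p/N}(T)\leq\frac1N\sum_{j=1}^N\Sigma_p(T_j).
\]
\end{proposition}

\begin{proof}
Put $b_i=s_i(T_1)\cdots s_i(T_N)$. The Horn inequality states that $\prod_{i\leq n}s_i(T)\leq\prod_{i\leq n}b_i$ for all $n$. By the Weyl lemma, such inequalities between non-increasing non-negative sequences imply that $\sum s_i(T)^q\leq\sum b_i^q$ for every $q>0$. For both facts see \cite[Chapter II, \S\S 3, 4]{GK}. Take $q=p/N$. The inequality between the geometric and arithmetic means gives $b_i^{p/N}\leq N^{-1}\sum_j s_i(T_j)^p$, and we sum over $i$.
\end{proof}

\medskip

{\bf 2.}
Throughout, $d\geq2$. We write $\|\cdot\|_G$ for the norm in $L_2(G)$ and omit $G$ if $G=\R^d$. The Lebesgue measure of $G$ is $|G|$, and $G_t=\{x:\dist(x,G)<t\}$. Cubes are open, with edges parallel to the axes, and $\theta Q$ is the cube $Q$ dilated $\theta$ times about its centre.

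If $Q$ has side $r$, then
\begin{equation}
\|v\|_Q\leq r\|\nabla v\|_Q
\label{eq:poincare}
\end{equation}
both for $v\in H^1(Q)$ with zero mean and for $v\in H_0^1(Q)$. We also need a dual form of this inequality. Suppose that $g\in L_2$ vanishes almost everywhere outside a union of disjoint cubes of side $r$ and has zero mean on each of them. Subtracting from $\phi\in H^1(\R^d)$ its mean on each cube, we find that
\begin{equation}
|(g,\phi)|\leq r\|g\|\,\|\nabla\phi\|.
\label{eq:dual}
\end{equation}

\medskip

{\bf 3.}
Let $\Omega\subset\R^d$ be any open set. Functions take values in $\C^k$, and elements of $H_0^1(\Omega)$ are extended by zero. Let $A(x)$, $x\in\R^d$, be a measurable family of linear maps of $\C^{kd}$ such that
\begin{equation}
|A(x)|\leq c_1,\qquad \Re(A\nabla v,\nabla v)\geq c_0\|\nabla v\|^2,\quad v\in H_0^1(\Omega),\quad c_0>0.
\label{eq:ell}
\end{equation}
By the Korn inequality, this covers linear elasticity. For real $A$, everything below applies equally to real-valued functions. In \S\S 2, 3 the positive constants $C$, $c$ depend only on $d$, $k$, $c_0$, $c_1$.

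For a bounded open set $G$, let $\cN(G)$ consist of all $u\in H^1_{loc}(G)$ such that $\nabla u\in L_2(G)$, $\chi u\in H_0^1(\Omega)$ for every $\chi\in C_0^\infty(G)$, and
\begin{equation}
(A\nabla u,\nabla v)=0,\qquad v\in H_0^1(\Omega\cap G).
\label{eq:weak}
\end{equation}
These are the solutions in $\Omega\cap G$ with the Dirichlet condition on $G\cap\partial\Omega$. By approximation, $\chi u\in H^1_0(\Omega\cap G)$ for every Lipschitz function $\chi$ with compact support in $G$.

Let $\cH(G)$ be the closure of $\nabla\cN(G)$ in $L_2(G)$. For $G\subset G'$, restriction defines an operator
\[
T(G,G'):\cH(G')\to\cH(G),\qquad \|T(G,G')\|\leq1,
\]
and $T(G,G'')=T(G,G')T(G',G'')$ if $G\subset G'\subset G''$.

The equation enters only through the Caccioppoli inequality.

\begin{proposition}\label{cacc}
If $u\in\cN(G)$ and $\chi$ is a real Lipschitz function with compact support in $G$, then $\|\nabla(\chi u)\|\leq C\|\,|\nabla\chi|\,u\|$.
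\end{proposition}

\begin{proof}
Put $X=\nabla(\chi u)$ and $Y=u\otimes\nabla\chi$. Then $\chi\nabla u=X-Y$ and $\nabla(\chi^2u)=\chi(X+Y)$. Hence (\ref{eq:weak}) with $v=\chi^2u$ reads $(A(X-Y),X+Y)=0$. Together with (\ref{eq:ell}), this gives $c_0\|X\|^2\leq c_1(2\|X\|\,\|Y\|+\|Y\|^2)$, whence $\|X\|\leq C\|Y\|$.
\end{proof}

\section{Widths of spaces of solutions}

{\bf 1.}
We begin with a single layer. For it, a crude Schatten class is sufficient.

\begin{proposition}\label{layer}
For every bounded open set $G$ and every $t>0$,
\[
\Sigma_{d+1}(T(G,G_t))\leq Ct^{-d}|G_t\setminus G|.
\]
\end{proposition}

\begin{proof}
Let $\chi(x)$ be the function of $\dist(x,G)$ which equals $1$ for distances up to $t/3$, vanishes for distances from $2t/3$ on, and is linear in between. Then $|\nabla\chi|\leq3/t$, and $\nabla\chi=0$ outside the set
\[
L=\{x: t/3\leq\dist(x,G)\leq2t/3\}.
\]
Take a grid of cubes of side $\eta t$, where $0<\eta\leq(4\sqrt d)^{-1}$. The cubes meeting $L$ lie, together with their closures, in $G_t\setminus G$. Their number is therefore at most $(\eta t)^{-d}|G_t\setminus G|$. If $u\in\cN(G_t)$ has zero mean on each of them, then Proposition~\ref{cacc} and (\ref{eq:poincare}) give
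\begin{equation}
\|\nabla u\|_G\leq Ct^{-1}\|u\|_L\leq C_0\eta\|\nabla u\|_{G_t}.
\label{eq:step}
\end{equation}
We may assume that $C_0\geq4\sqrt d$. Given $s\in(0,1)$, put $\eta=s/C_0$.

Suppose that $\|\nabla u\|_G>s\|\nabla u\|_{G_t}$ for all non-zero elements of a finite-dimensional subspace of $\nabla\cN(G_t)$. Lift it to a subspace of $\cN(G_t)$ of the same dimension. By (\ref{eq:step}), no non-zero element of the lifted subspace has all the above means equal to zero. Consequently,
\[
n(s,T(G,G_t))\leq kC_0^d\,s^{-d}t^{-d}|G_t\setminus G|,\qquad 0<s<1.
\]
Since $n(s,T(G,G_t))=0$ for $s\geq1$, the assertion follows from (\ref{eq:sigma}).
\end{proof}

\medskip

{\bf 2.}
Multiplying the operators of many layers, we arrive at the sharp bound.

\begin{theorem}\label{widths}
Let condition $(\ref{eq:ell})$ hold, let $D\neq\emptyset$ be a bounded open set and let $\delta>0$. Put $T=T(D,D_\delta)$ and $\gamma=\delta^{-d}|D_\delta\setminus D|$. Then
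\begin{equation}
\Sigma_q(T)\leq C\gamma q^{1-d},\qquad 0<q\leq1,
\label{eq:q}
\end{equation}
and
\begin{equation}
s_n(T)\leq\exp\bigl(1-c(n/\gamma)^{1/(d-1)}\bigr),\qquad n\geq1.
\label{eq:sn}
\end{equation}
\end{theorem}

\begin{proof}
Put $p=d+1$, $N=\lceil p/q\rceil$, $t=\delta/N$ and $D_0=D$. Since $(D_{(j-1)t})_t=D_{jt}$, Proposition~\ref{layer} applies to every factor of the product
\[
T=T(D_0,D_t)\,T(D_t,D_{2t})\cdots T(D_{(N-1)t},D_{Nt}).
\]
The layers $D_{jt}\setminus D_{(j-1)t}$ are disjoint, and their union is $D_\delta\setminus D$. As $s_n(T)\leq1$ and $p/N\leq q$, Proposition~\ref{holder} yields
\[
\Sigma_q(T)\leq\Sigma_{p/N}(T)\leq CN^{-1}t^{-d}|D_\delta\setminus D|=C\gamma N^{d-1}.
\]
This proves (\ref{eq:q}), because $N\leq2p/q$.

It follows that $ns_n(T)^q\leq C\gamma q^{1-d}$. Put $\tau=(n/(eC\gamma))^{1/(d-1)}$ with this constant $C$. If $\tau\geq1$, we choose $q=1/\tau$ and obtain $s_n(T)\leq e^{-\tau}$. If $\tau<1$, then $s_n(T)\leq1\leq e^{1-\tau}$.
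\end{proof}

\begin{remark}
Let $\Omega=\R^d$, $k=1$, $A=I$, let $D$ be the unit ball and let $\delta\leq1$. Homogeneous harmonic polynomials of degree $i\geq1$ produce the singular number $(1+\delta)^{1-i-d/2}$, with multiplicity of order $i^{d-2}$. Hence $s_n(T)\geq\exp(-C\delta n^{1/(d-1)})$, while $\gamma\asymp\delta^{1-d}$. Thus (\ref{eq:sn}) is sharp both in $n$ and in $\delta$.
\end{remark}

\medskip

{\bf 3.}
For the applications we need to control the function as well as its gradient, and to gain from a large ratio of the two domains. For a cube $Q$ of side $r$, put
\[
[v]_Q=\|\nabla v\|_Q+r^{-1}\|v\|_Q.
\]

\begin{proposition}\label{cubes}
There is an integer $n_0=n_0(d,k,c_0,c_1)\geq1$ with the following property. For every cube $Q$ and all integers $j\geq1$, $n\geq n_0$, there is a space $W\subset\cN(Q)$ with $\dim W\leq n$ such that
\[
\inf_{w\in W}[u-w]_Q\leq2\exp\bigl(-cjn^{1/(d-1)}\bigr)\|\nabla u\|_{2^jQ},\qquad u\in\cN(2^jQ).
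\]
The space $W$ depends on $A$ only through its restriction to $2^jQ$.
\end{proposition}

\begin{proof}
The set $\cN(Q)$ is a closed subspace of $H^1(Q)$. Let $\cN_0$ consist of its elements with zero mean. It has codimension at most $k$ and, by (\ref{eq:poincare}), is complete in the norm $\|\nabla v\|_Q$. In particular, $\nabla\cN(Q)$ is closed and equals $\cH(Q)$. Put
\[
Z=\{z\in\cN(Q):\nabla z\perp\nabla\cN_0\}.
\]
Then $Z\cap\cN_0=\{0\}$, so that $\dim Z\leq k$. Orthogonal projection of gradients shows that every $v\in\cN(Q)$ can be written as $v_0+z$, where $v_0\in\cN_0$, $z\in Z$ and $\|\nabla v_0\|_Q\leq\|\nabla v\|_Q$. Hence
\begin{equation}
\inf_{z\in Z}[v-z]_Q\leq2\|\nabla v\|_Q.
\label{eq:Z}
\end{equation}

Since $Q_{r/2}\subset2Q$, estimate (\ref{eq:q}) gives $\Sigma_q(T(Q,2Q))\leq C_1q^{1-d}$ for all cubes. The operator $T=T(Q,2^jQ)$ is a product of $j$ such factors. A second application of Proposition~\ref{holder} shows that
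\[
\Sigma_{q/j}(T)\leq C_1q^{1-d},\qquad 0<q\leq1.
\]
Define $q$ by $q^{1-d}=(n-k)/(eC_1)$; then $q\leq 1$ if $n_0$ is large. We obtain $s_{n-k}(T)\leq e^{-j/q}$. By (\ref{eq:schmidt}), there is a space $W_1\subset\cN(Q)$ of dimension at most $n-k$ such that
\[
\min_{w\in W_1}\|\nabla(u-w)\|_Q\leq e^{-j/q}\|\nabla u\|_{2^jQ}.
\]
In view of (\ref{eq:Z}), we can take $W=W_1+Z$.
\end{proof}

Proposition~\ref{cacc} gives $r\|\nabla u\|_{2Q}\leq C\|u\|_{3Q}$ for $u\in\cN(3Q)$. So the case $j=1$ implies

\begin{corollary}\label{green}
For every cube $Q$ and every $\varepsilon\in(0,1/2]$, there is an orthogonal projection $\Pi$ in $L_2(Q)$, of rank at most $C|\log\varepsilon|^{d-1}$, such that $\|u-\Pi u\|_Q\leq\varepsilon\|u\|_{3Q}$ for all $u\in\cN(3Q)$.
\end{corollary}

This applies, in particular, to the Green function $u=G(\cdot,y)$ of a real scalar problem (\ref{eq:main}), for all $y$ outside the closure of $3Q$. Expanding $\Pi G(\cdot,y)$ in a basis of the range of $\Pi$, we get a separable approximation $\sum_i a_i(x)b_i(y)$ with $O(|\log\varepsilon|^{d-1})$ terms.

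\section{Local methods for rough media}

In \S\S 4, 5 the set $\Omega$ is bounded and non-empty, and functions are real and scalar. We denote by $\cA$ the class of all measurable real symmetric matrices with $c_0I\leq A(x)\leq c_1I$, normalized so that $0<c_0<1<c_1$. Constants may now depend also on $\Omega$. They never depend on $A\in\cA$ or on $h$, $\ell$, $m$.

\medskip

{\bf 1.}
The cubes $K$ of the grid $h\mathbb Z^d$ will be called cells. For an integer $\ell\geq1$, the patch of $K$ is $\omega_K=(2\ell+1)K$. We always assume that $\ell h\leq1$.

\begin{definition}
A local method with parameters $h,\ell,m$ assigns to every cell $K$ and every $A\in\cA$ a space $V_K(A)\subset H_0^1(\Omega)$ of dimension at most $m$. The functions of $V_K(A)$ vanish outside $\omega_K$, and $V_K(A)=V_K(\tilde A)$ whenever $A=\tilde A$ on $\omega_K$.
\end{definition}

Nothing else is required of the rule $A\mapsto V_K(A)$. Put $V(A)=\sum_KV_K(A)$; clearly, $\dim V(A)\leq Cmh^{-d}$. The error of the method is
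\[
\sup_{A\in\cA}\ \sup_{\|f\|_\Omega\leq1}\ \inf_{v\in V(A)}\|\nabla(u-v)\|,
\]
where $u$ solves (\ref{eq:main}). By the C\'ea lemma, it is equivalent to the worst-case error of the Galerkin solution. Let $\cE(h,\ell,m)$ be its infimum over all local methods, and let $\nu=(m\ell^d)^{1/(d-1)}$.

We extend $f$ by zero. For a cube $Q$ of side $r$, let $R_Qf\in H_0^1(\Omega\cap Q)$ be the solution of the Dirichlet problem in $\Omega\cap Q$. By (\ref{eq:poincare}),
\begin{equation}
[R_Qf]_Q\leq Cr\|f\|_Q.
\label{eq:R}
\end{equation}
Moreover, $u-R_Qf\in\cN(Q)$.

Local approximations will be glued by a partition of unity, as in \cite{MB,BL}. For the cubes $Q$ of a grid of side $r$, put $Q'=\frac32Q$ and choose $\varphi_Q\in C_0^\infty(Q')$ such that $\varphi_Q\geq0$, $\sum\varphi_Q=1$ and $|\nabla\varphi_Q|\leq C/r$. The cubes $Q'$ have bounded overlap. Therefore, for any $v_Q\in H^1(Q')$,
\begin{equation}
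\Bigl\|\nabla\Bigl(u-\sum_Q\varphi_Qv_Q\Bigr)\Bigr\|^2\leq C\sum_Q[u-v_Q]_{Q'}^2.
\label{eq:pu}
\end{equation}

\begin{proposition}\label{upper}
We have $\cE(h,\ell,m)\leq C(hm^{-1/d}+e^{-c\nu})$.
\end{proposition}

\begin{proof}
Put $b=\lfloor(\ell+1)/2\rfloor\geq\ell/2$ and group the cells into cubes $Q$ of side $r=bh$. Since $2b-1\leq\ell$, we have $3Q\subset\omega_K$ for every cell $K\subset Q$. So we may construct for each $Q$ up to $n=mb^d$ functions, supported in $3Q$ and determined by $A$ on $3Q$, and then distribute them among the cells of $Q$. If $n<2n_0$, then $\nu\leq C$ and the choice $V_K=\{0\}$ is sufficient. Assume that $n\geq2n_0$.

Divide $3Q$ into $\lfloor(n/2)^{1/d}\rfloor^d$ equal cubes, and let $\Pi$ be the orthogonal projection in $L_2(3Q)$ onto the functions that are constant on each of them. The range $U$ of $R_{3Q}\Pi$ has dimension at most $n/2$. By (\ref{eq:dual}) and (\ref{eq:poincare}),
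\[
[R_{3Q}(f-\Pi f)]_{Q'}\leq Crn^{-1/d}\|f\|_{3Q}=Chm^{-1/d}\|f\|_{3Q}.
\]
Let $W$ be the space of dimension at most $\lfloor n/2\rfloor$ given by Proposition~\ref{cubes} for the cube $Q'$ and $j=1$. Since $2Q'=3Q$ and $u-R_{3Q}f\in\cN(3Q)$, it follows from (\ref{eq:R}) that, for some $w\in W$,
\[
[u-R_{3Q}f-w]_{Q'}\leq Ce^{-c\nu}\bigl(\|\nabla u\|_{3Q}+\|f\|_{3Q}\bigr).
\]

The space $\varphi_Q(U+W)$ lies in $H_0^1(\Omega)$, has dimension at most $n$, and depends only on $A$ in $3Q$. We assign it to $Q$. It remains to apply (\ref{eq:pu}) with $v_Q=R_{3Q}\Pi f+w$, using the bounded overlap of the cubes $3Q$ and the estimate $\|\nabla u\|\leq C\|f\|$.
\end{proof}

\medskip

{\bf 2.}
To bound the error from below, we hide from the method a perturbation of the medium. The perturbation creates, inside many small balls, harmonic polynomials that the method does not represent.

\begin{proposition}\label{lower}
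There is $r_0=r_0(\Omega)\in(0,1]$ such that $\cE(h,\ell,m)\geq c(hm^{-1/d}+e^{-C\nu})$ for $\ell h\leq r_0$.
\end{proposition}

\begin{proof}
Fix a local method, and let $n=\dim V(I)$. The span of the first $n+1$ eigenfunctions of the Dirichlet Laplacian contains a function $u\neq0$ with $\nabla u\perp\nabla V(I)$. Comparison with a cube contained in $\Omega$ shows that $\lambda_{n+1}\leq C(n+1)^{2/d}$. Hence
\[
\|\Delta u\|_\Omega\leq\lambda_{n+1}^{1/2}\|\nabla u\|\leq Ch^{-1}m^{1/d}\|\nabla u\|,
\]
and the error is at least $chm^{-1/d}$.

We turn to the second term. Fix a cube $Q_0$ whose closure lies in $\Omega$ and a function $u_0\in C_0^\infty(\Omega)$ equal to $x_1$ on $Q_0$. Put $f=-\Delta u_0$ and $r=6\sqrt d\,\ell h$. If $r_0$ is small, then $Q_0$ contains at least $cr^{-d}$ disjoint balls $B(y,2r)$. In each of them we use the variable $z=(x-y)/r$, and we write $B_s=\{|z|<s\}$.

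A patch has diameter at most $r/2$. So every patch meeting $B(y,r/2)$ lies in $B(y,r)$, and there are at most $C\ell^d$ such patches. Let $Z_y$ be the subspace of $L_2(B(y,r/2);\R^d)$ spanned by the constant vector $e_1=\nabla x_1$ and the restrictions of $\nabla V(I)$. Then $\dim Z_y\leq Cm\ell^d$. Harmonic polynomials of degree at most $N$ that vanish at the origin form a space of dimension at least $cN^{d-1}$. Therefore, with $N\leq C\nu$, one of them, $p=p_y$, satisfies
\[
(\nabla p)((x-y)/r)\perp Z_y,\qquad \|\nabla p\|_{B_3}=1.
\]
By the mean value theorem, $|p|+|\nabla p|\leq C$ on $B_2$. The gradients of the homogeneous components of $p$ are orthogonal on every ball $B_s$, whence
\begin{equation}
\|\nabla p\|_{B_{1/2}}\geq6^{-N-d/2}.
\label{eq:doubling}
\end{equation}

Define the skew-symmetric matrix
\[
S_{ij}(z)=\int_0^1t^{d-2}\bigl(z_j(\partial_ip)(tz)-z_i(\partial_jp)(tz)\bigr)\,dt.
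\]
Then $|S|\leq C$ on $B_2$. Since $\Delta p=0$,
\[
\sum_j\partial_jS_{ij}(z)=\int_0^1\frac{d}{dt}\bigl(t^{d-1}(\partial_ip)(tz)\bigr)\,dt=\partial_ip(z).
\]
Fix $\chi\in C_0^\infty(B_2)$ equal to $1$ on $B_1$. The field $\chi\nabla p+S\nabla\chi$ has components $\sum_j\partial_j(\chi S_{ij})$ and is therefore divergence free. For a small $\eta>0$, put
\[
u=x_1+\eta r(\chi p)(z),\qquad J=e_1+\eta(\chi\nabla p+S\nabla\chi)(z)
\]
in each ball $B(y,2r)$, and put $u=u_0$, $J=\nabla u_0$ elsewhere. Then $u\in C_0^\infty(\Omega)$ and $-\dv J=f$.

Write $g=\nabla u$ and $w=J-g$. In the balls we have $|g-e_1|+|w|\leq C\eta$, and $w$ vanishes outside the annuli $1\leq|z|<2$. Define
\[
A=I+\frac{wg^t+gw^t}{|g|^2}-\frac{\langle w,g\rangle\,gg^t}{|g|^4}
\]
in the balls, and $A=I$ elsewhere. This matrix is symmetric, $Ag=J$ and $|A-I|\leq C\eta$. We fix $\eta=\eta(d,c_0,c_1)$ so small that $A\in\cA$. Thus $u$ solves (\ref{eq:main}).

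On each ball $B(y,r)$ we have $A=I$. Hence $V_K(A)=V_K(I)$ for all patches meeting $B(y,r/2)$. For every $v\in V(A)$, the restriction of $e_1-\nabla v$ to $B(y,r/2)$ thus belongs to $Z_y$, while $\nabla u=e_1+\eta(\nabla p)(z)$ there. By orthogonality and (\ref{eq:doubling}),
\[
\|\nabla(u-v)\|^2\geq\sum_y\eta^2r^d\|\nabla p_y\|_{B_{1/2}}^2\geq c\,6^{-2N}.
\]
Since $f$ is fixed and $N\leq C\nu$, the error is at least $ce^{-C\nu}$.
\end{proof}

Together, the two propositions solve the localization problem.

\begin{theorem}\label{law}
Let $\ell,m\geq1$ and $\ell h\leq r_0$. Then $\cE=\cE(h,\ell,m)$ satisfies the two-sided estimate $(\ref{eq:law})$. In particular, there is a constant $C_*$ such that $\cE\leq Ch$ whenever
\[
m\ell^d\geq C_*|\log h|^{d-1}.
\]
Conversely, if $\cE\leq h^\alpha$ for some $\alpha>0$ and $h\leq h_0(\alpha)$, then $m\ell^d\geq c(\alpha|\log h|)^{d-1}$.
\end{theorem}

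\begin{remark}
The lower bound $ce^{-C\nu}$ was obtained with a single smooth right-hand side and with smooth coefficients of arbitrarily small fixed contrast. Note also that Theorem~\ref{law} concerns approximation only. It does not estimate the condition number of a basis of $V(A)$.
\end{remark}

\medskip

{\bf 3.}
Let us now keep the supports local but allow the trial functions to depend on the whole medium. The splitting of $u$ into a near and a far part, used in \cite{GGS}, can then be repeated on a doubly exponential sequence of scales.

\begin{theorem}\label{loglog}
For every $A\in\cA$ and $h\leq1/10$, there are spaces $V_K\subset H_0^1(\Omega\cap K')$, where $K'=\frac32K$, such that $\dim V_K\leq C\log|\log h|$ and, for all $f\in L_2(\Omega)$,
\[
\inf\Bigl\{\|\nabla(u-v)\|: v\in\sum_KV_K\Bigr\}\leq Ch\|f\|.
\]
\end{theorem}

\begin{proof}
Only the cells with $K'\cap\Omega\neq\emptyset$ matter. For such a cell put $u_j=R_{2^jK'}f$. There is a positive integer $i\leq C\log|\log h|$ such that $2^jK'\supset\Omega$ for $j=2^i$ and all these cells. For this $j$ we have $u_j=u$, and so
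\[
u=u_1+\sum_{j=1,2,4,\ldots,2^{i-1}}(u_{2j}-u_j).
\]
Here $u_{2j}-u_j\in\cN(2^jK')$ and, by (\ref{eq:R}),
\[
[u_1]_{K'}\leq Ch\|f\|_{2K'},\qquad \|\nabla(u_{2j}-u_j)\|\leq C4^jh\|f\|_{4^jK'}.
\]

In Proposition~\ref{cubes}, fix $n\geq n_0$ so large that $\exp(-cn^{1/(d-1)})\leq2^{-d-3}$. This $n$ does not depend on $j$. We obtain spaces $W_{K,j}\subset\cN(K')$ of dimension at most $n$, independent of $f$, and elements $w_{K,j}\in W_{K,j}$ such that
\[
e_{K,j}:=[u_{2j}-u_j-w_{K,j}]_{K'}\leq C2^{-(d+1)j}h\|f\|_{4^jK'}.
\]
Every point lies in at most $C4^{jd}$ of the cubes $4^jK'$. Hence $(\sum_Ke_{K,j}^2)^{1/2}\leq C2^{-j}h\|f\|$, which is summable in $j$.

Put $V_K=\varphi_K\sum_jW_{K,j}$, so that $\dim V_K\leq ni$. The error bound follows from (\ref{eq:pu}) with $v_K=\sum_jw_{K,j}$ and the triangle inequality.
\end{proof}

We do not know whether the factor $\log|\log h|$ can be removed.

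\section{Super-localization}

The method of \cite{HP} is a local method of a special form. Its trial functions are $R_{\omega_K}g_K$, where the right-hand sides $g_K$ are piecewise constant. In this section $\Omega=(0,1)^d$, the number $1/h$ is an integer, and all cells are taken in $\Omega$.

\medskip

{\bf 1.}
Let $\mathcal P_K$ be the set of functions $g$ with $\|g\|=1$ that are constant on cells and vanish outside $\omega_K\cap\Omega$. Let $Y_K$ consist of the solutions $v\in H^1(\omega_K\cap\Omega)$ of $\dv A\nabla v=0$ that vanish on the part of the boundary lying on $\partial\Omega$. After extension by zero, $Y_K\subset\cN(\omega_K)$. The error made in replacing the global solution with right-hand side $g$ by $R_{\omega_K}g$ is measured in \cite{HP} by
\[
\sigma_K(g)=\sup\bigl\{|(g,v)|: v\in Y_K,\ \|v\|_{H^1(\omega_K\cap\Omega)}\leq1\bigr\}.
\]
The super-localization conjecture asserts that, up to a factor polynomial in $h^{-1}$ and $\ell$, the minimum of this quantity is bounded by $\exp(-c\ell^{d/(d-1)})$. It holds without any such factor.

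\begin{theorem}\label{slod}
For every $A\in\cA$ and every cell $K$,
\[
\min_{g\in\mathcal P_K}\sigma_K(g)\leq C\exp\bigl(-c\,\ell^{d/(d-1)}\bigr).
\]
\end{theorem}

\begin{proof}
Let $n+1$ be the number of cells contained in $Q\cap\Omega$, where $Q=\frac12\omega_K$. Since $\ell h\leq 1$, we have $n+1\geq(\ell/2)^d$. If $n<n_0$, it suffices to note that $\sigma_K(g)\leq1$. Otherwise, take the space $W$ from Proposition~\ref{cubes} with $j=1$. Some $g\in\mathcal P_K$ supported on these $n+1$ cells is orthogonal to $W$. For $v\in Y_K\subset\cN(2Q)$ we then have
\[
|(g,v)|\leq\inf_{w\in W}\|v-w\|_Q\leq C\exp\bigl(-cn^{1/(d-1)}\bigr)\|\nabla v\|_{\omega_K}.\qedhere
\]
\end{proof}

\medskip

{\bf 2.}
The error analysis in \cite{HP} assumes, in addition, that the chosen functions $g_K\in\mathcal P_K$ satisfy
\begin{equation}
\Bigl\|\sum_Ka_Kg_K\Bigr\|^2\geq\rho^2\sum_Ka_K^2\quad\text{for all real } a_K,
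\label{eq:riesz}
\end{equation}
with $\rho^{-1}$ polynomial in $h^{-1}$ and $\ell$. This is not compatible with Theorem~\ref{slod} uniformly in $A$.

\begin{proposition}\label{unstable}
Let $\ell h\leq1/10$. There is a smooth $A\in\cA$, equal to $I$ outside one cell, such that every family $g_K\in\mathcal P_K$ obeying $(\ref{eq:riesz})$ satisfies
\[
\max_K\sigma_K(g_K)\geq c\rho\,h\,\ell^{-d}e^{-4\pi\ell}.
\]
\end{proposition}

\begin{proof}
Let $K_0$ be a cell whose closure contains the centre of $\Omega$, let $y$ be the centre of $K_0$, and put $z=(x-y)/h$. The harmonic function $v_0(z)=e^{2\pi z_1}\cos2\pi z_2$ has zero mean on every cell.

Fix a non-negative $\psi\in C_0^\infty((-1/2,1/2)^d)$, $\psi\not\equiv0$. For a small fixed $\eta>0$, the map $\Phi(z)=z+\eta\psi(z)\nabla v_0(z)$ is a diffeomorphism, and the matrix
\[
A(x)=\det\Phi'(z)\,\bigl(\Phi'(z)^t\,\Phi'(z)\bigr)^{-1}
\]
belongs to $\cA$. By the usual change of variables, $v(x)=v_0(\Phi(z))$ solves $\dv A\nabla v=0$. Its mean on $K_0$ equals $\eta\int\psi|\nabla v_0|^2dz+O(\eta^2)$, which is a positive constant. Its means on all other cells are still zero.

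Let $e_0$ be the characteristic function of $K_0$ multiplied by $h^{-d/2}$. The matrix of the family $\{g_K\}$ in the basis of normalized characteristic functions of cells is square. So (\ref{eq:riesz}) implies the same lower bound for its transpose, and $\sum_K(g_K,e_0)^2\geq\rho^2$. At most $(3\ell)^d$ terms of this sum are non-zero. Hence $|(g_K,e_0)|\geq\rho(3\ell)^{-d/2}$ for some $K$ with $K_0\subset\omega_K$, and
\[
|(g_K,v)|=|(g_K,e_0)|\,|(e_0,v)|\geq c\rho\,\ell^{-d/2}h^{d/2}.
\]
On $\omega_K$ all coordinates of $z$ are at most $2\ell+1/2$ in modulus. Therefore the closure of $\omega_K$ lies in $\Omega$, so that $v\in Y_K$, and
\[
\|v\|_{H^1(\omega_K)}\leq Ch^{-1}(\ell h)^{d/2}e^{4\pi\ell}.
\]
Dividing, we obtain the assertion.
\end{proof}

For this medium and $\ell$ of order $|\log h|$, the constant $\rho$ of any family of minimizers in Theorem~\ref{slod} decays faster than every power of $h$. The spaces of Proposition~\ref{upper} are not tied to piecewise constant right-hand sides and need no assumption of this kind.

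\section{Maxwell and Helmholtz equations}

Equations of wave propagation at a fixed frequency are not coercive, and the Maxwell operator has, moreover, an infinite-dimensional kernel. Only the estimate for a single layer has to be changed. It is convenient to write the equations as first-order systems.

\medskip

{\bf 1.}
Consider the system
\begin{equation}
\sum_{j=1}^d\partial_j(A_j(x)u)+B(x)u=0,
\label{eq:first}
\end{equation}
where $A_j$, $B$ are measurable $k'\times k$ matrices with $|A_j|\leq c_1$ and $|B|\leq\varkappa$, $\varkappa>0$. For a distribution $F$ put
\[
\|F\|_{-1}=\sup\{|(F,\phi)|:\phi\in C_0^\infty(\R^d),\ \|\nabla\phi\|\leq1\}.
\]
In place of (\ref{eq:ell}) we assume that
\begin{equation}
c_0\|v\|\leq\Bigl\|\sum_j\partial_j(A_jv)\Bigr\|_{-1},\qquad v\in L_2(\R^d;\C^k).
\label{eq:apriori}
\end{equation}
Now $\cH(G)$ denotes the space of all solutions $u\in L_2(G)$ of (\ref{eq:first}), and $T(G,G')$ is again the restriction.

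\begin{theorem}\label{waves}
Let $(\ref{eq:apriori})$ hold, let $D$, $\delta$, $\gamma$ be as in Theorem~$\ref{widths}$, and let $R$ be the diameter of $D_\delta$. Then
\[
n(\varepsilon,T(D,D_\delta))\leq C\bigl(\gamma|\log\varepsilon|^{d-1}+(1+\varkappa R)^d\bigr),\qquad 0<\varepsilon\leq1/e,
\]
where $C$ depends only on $d$, $k$, $k'$, $c_0$, $c_1$.
\end{theorem}

\begin{proof}
Let $G_t\subset D_\delta$, and take $\chi$, $\eta$ as in the proof of Proposition~\ref{layer}. For $u\in\cH(G_t)$ we have $\sum_j\partial_j(A_j\chi u)=g_1+g_2$, where
\[
g_1=\sum_j(\partial_j\chi)A_ju,\qquad g_2=-\chi Bu.
\]
We require that $g_1$ have zero mean on all cubes of a grid of side $\eta t$, and that $g_2$ have zero mean on all cubes of a grid of side $\eta/\varkappa$. This amounts to at most $C\eta^{-d}\Lambda$ linear conditions on $u$, where
\[
\Lambda=t^{-d}|G_t\setminus G|+(1+\varkappa R)^d.
\]
Under these conditions, (\ref{eq:apriori}) and (\ref{eq:dual}) give
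\[
c_0\|u\|_G\leq\eta t\|g_1\|+\eta\varkappa^{-1}\|g_2\|\leq C\eta\|u\|_{G_t}.
\]
Thus $n(s,T(G,G_t))\leq Cs^{-d}\Lambda$ for $0<s<1$, and $\Sigma_{d+1}(T(G,G_t))\leq C\Lambda$.

Factor $T=T(D,D_\delta)$ into $N=\lceil(d+1)/q\rceil$ layers, as in the proof of Theorem~\ref{widths}. Since Proposition~\ref{holder} averages over the layers, the term $(1+\varkappa R)^d$ appears only once:
\[
\Sigma_q(T)\leq C\bigl(\gamma q^{1-d}+(1+\varkappa R)^d\bigr),\qquad 0<q\leq1.
\]
Finally, $n(\varepsilon,T)\leq\varepsilon^{-q}\Sigma_q(T)$, and we take $q=1/|\log\varepsilon|$.
\end{proof}

\medskip

{\bf 2.}
Let us check (\ref{eq:apriori}) for the two equations of the title. Let $M(x)$ be a bounded measurable $d\times d$ matrix with $\Re M(x)\geq c>0$. Split $v\in L_2(\R^d;\C^d)$ into its gradient part $v_1$ and its solenoidal part $v_2$. The Fourier transform shows that $\|v_2\|\leq C\|\curl v\|_{-1}$, where $\curl v=(\partial_iv_j-\partial_jv_i)_{i<j}$ is formed from the components of $v$. Since $v_1$ is a limit of gradients of test functions,
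\[
c\|v_1\|^2\leq\Re(Mv_1,v_1)\leq\bigl(\|\dv Mv\|_{-1}+C\|v_2\|\bigr)\|v_1\|.
\]
Consequently,
\begin{equation}
\|v\|\leq C\bigl(\|\curl v\|_{-1}+\|\dv Mv\|_{-1}\bigr).
\label{eq:divcurl}
\end{equation}

Suppose that $d=3$ and that the permittivity $M_1(x)$ and the permeability $M_2(x)$ are matrices of this kind. The Maxwell system
\[
\curl E=i\lambda M_2H,\qquad \curl H=-i\lambda M_1E,\qquad \dv M_1E=\dv M_2H=0
\]
has the form (\ref{eq:first}) for $u=(E,H)$, and (\ref{eq:apriori}) follows from (\ref{eq:divcurl}).

For the Helmholtz equation $-\dv M\nabla w=\lambda^2b(x)w$ with a bounded function $b$, put $u=(u',u_0)=(\nabla w,\lambda w)$. Then
\[
\curl u'=0,\qquad \dv Mu'+\lambda bu_0=0,\qquad \nabla u_0-\lambda u'=0.
\]
Here (\ref{eq:apriori}) follows from (\ref{eq:divcurl}) and the identity $\|\nabla v_0\|_{-1}=\|v_0\|$ for scalar $v_0\in L_2(\R^d)$.

In both cases one can take $\varkappa=C|\lambda|$, $\lambda\neq0$. Thus, for fixed $D$ and $\delta$, all waves in $D_\delta$ are approximated on $D$, with error at most $\varepsilon\|u\|_{D_\delta}$, by a space of dimension $O(|\lambda|^d+|\log\varepsilon|^{d-1})$. No smoothness of the medium is needed.

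\end{document}
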